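\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\err}{err}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The $p$-Calder\'on problem with discontinuous conductivities]{The Calder\'on problem for the $p$-Laplace equation with discontinuous conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove uniqueness in the $p$-Calder\'on problem for discontinuous conductivities, in dimensions $n\ge3$ and for every $p\neq2$. If two bounded measurable, possibly anisotropic conductivities have the Runge approximation property and the same Dirichlet-to-Neumann map, then they differ by a change of variables, and they coincide if they are scalar. We verify the Runge property for piecewise smooth conductivities with unknown interfaces and for a residual set of bounded measurable conductivities. The proof is based on Clarkson's inequalities and on large solutions that act as conductors or insulators inside the unknown medium.
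\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the recovery of a discontinuous conductivity from boundary measurements for a nonlinear equation.

We first recall the linear problem. Smooth scalar conductivities in dimensions $n\ge3$ are determined by the Dirichlet-to-Neumann (DN) map \cite{SU}. Jumps were treated by Kohn and Vogelius \cite{KV} for piecewise analytic conductivities and by Isakov \cite{Is} for inclusions. In the plane uniqueness holds for all bounded measurable conductivities \cite{AP}. Two recent preprints give uniqueness for smooth anisotropic conductivities \cite{O1} and nonuniqueness for bounded measurable scalar conductivities in $\R^3$ \cite{O2}.

Let $\Omega\subset\R^n$ be a bounded Lipschitz domain and $1<p<\infty$. A \emph{conductivity} is a measurable symmetric matrix function $A$ with $M^{-1}\Id\le A\le M\,\Id$ for some $M$. We consider the equation
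\begin{equation}\label{eq}
\dv J(\nabla u)=0,\qquad J(\xi)=(A\xi\cdot\xi)^{(p-2)/2}A\xi .
\end{equation}
The \emph{scalar} case $A=\sigma^{2/p}\Id$ is the weighted $p$-Laplace equation $\dv(\sigma|\nabla u|^{p-2}\nabla u)=0$. For $f,g\in W^{1,p}(\Omega)$ the DN map is defined by
\[
(\Lambda_Af,g)=\int_\Omega J(\nabla u)\cdot\nabla g\,dx,
\]
where $u\in f+W^{1,p}_0(\Omega)$ solves \eqref{eq}.

\bigskip
\textbf{Inverse Problem:} Determine $A$ from $\Lambda_A$, up to a change of variables fixing the boundary, without assuming that $A$ is continuous.
\bigskip

For $p\ne2$ the problem was introduced by Salo and Zhong \cite{SZ}, who recovered the boundary values of $\sigma$. Brander, Kar and Salo \cite{BKS} recovered the convex hull of an inclusion by the enclosure method and listed interior uniqueness as an open question. Further results under a sign condition are in \cite{BHKS,GKS}. Interior uniqueness is now known for \emph{smooth} coefficients. It is due to C\^arstea and Feizmohammadi \cite{CF} in the plane, to C\^arstea, Kar and Mishra \cite{CKM} on surfaces, and to Qiu, Xu, Zhao and Zhou \cite{QXZZ} for scalar conductivities in dimensions $n\ge3$. The last paper reports that Colbrook obtained the same theorem independently. These papers linearize the equation at a smooth solution without critical points, which is not available for discontinuous coefficients.

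Our main result, Theorem \ref{main}, holds for $n\ge3$ and $p\neq2$. It says that two conductivities with the Runge approximation property and the same DN map differ by a change of variables. No regularity is assumed. We also prove the Runge property in two classes, and obtain the following unconditional statements.
\begin{itemize}
\item A piecewise smooth scalar conductivity is determined by its DN map within that class. The interfaces, the background and the signs of the jumps are all unknown. In the setting of \cite{BKS} this determines the inclusion itself and a smooth conductivity inside it. It also contains the uniqueness theorem for smooth conductivities in \cite{QXZZ}.
\item On a residual set of bounded measurable anisotropic conductivities, the DN map is injective up to changes of variables. On a residual set of bounded measurable scalar conductivities it is injective.
\end{itemize}
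We do not prove uniqueness for \emph{all} bounded measurable conductivities. The main theorem reduces that question to the Runge property.

The proof uses no uniqueness theorem for a linear equation. A solution with a very large gradient in a set $V$ makes $V$ act on further perturbations as a perfect conductor if $p>2$, and as an insulator if $p<2$. The Runge property lets us place such sets inside the first medium. We do not know what the same boundary data do in the second medium, but Clarkson's inequalities \cite{Cl} control it well enough to match the points of the two media.

Several ideas come from earlier work. The use of Clarkson's inequalities to detect disjoint supports is Lamperti's \cite{La}. Large localized solutions appear in the linear theory in \cite{Ge}, and points are identified by the values of solutions in \cite{LLS}. Runge's theorem for the unweighted $p$-Laplacian is proved in the recent preprint \cite{Ru}. We need variable and discontinuous coefficients and give a full proof. It starts from Wolff's solutions \cite{Wo}, modulated as in \cite{QXZZ} but with a spherical phase.

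The paper is organized as follows. Section \ref{s2} contains the energy identities and two consequences of the Runge property. Section \ref{s3} proves the Runge property in the two classes above. The main result is stated and proved in Section \ref{s4}, which uses Section \ref{s3} only for the corollary. Section \ref{s5} contains some remarks.

\section{Energy differences and the Runge property}\label{s2}

From now on $n\ge3$ and $p\ne2$. Conductivities are extended by $\Id$ outside $\Omega$, and a \emph{solution} is a continuous weak solution of \eqref{eq}. We use the comparison and maximum principles and continuity up to a smooth boundary \cite{HKM}. For sequences of solutions, locally uniform convergence and convergence in $W^{1,p}_{\rm loc}$ are equivalent, and the limit is a solution. By uniform convexity, weak convergence of gradients together with convergence of energies implies strong convergence.

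\begin{definition}[Runge property]
A conductivity has the Runge property if the following holds. Let $K\subset K'\subset\R^n$ be compact sets such that every component of $\R^n\setminus K$ meets $\R^n\setminus K'$. Then every solution defined near $K$ is the limit, in $W^{1,p}$ of a neighbourhood of $K$, of solutions defined near $K'$.
\end{definition}

Put $W(\xi)=\frac1p(A\xi\cdot\xi)^{p/2}$ and $W^*(I)=\frac1{p'}(A^{-1}I\cdot I)^{p'/2}$, suppressing the variable $x$. The functions
\begin{align*}
B(\xi,\eta)&=W(\xi+\eta)-W(\xi)-J(\xi)\cdot\eta,\\
B^*(\xi,I)&=W^*(J(\xi)+I)-W^*(J(\xi))-\xi\cdot I
\end{align*}
are Legendre dual in the second variable. They satisfy the standard estimates
\begin{equation}\label{B}
\begin{split}
B(\xi,\eta)&\approx (J(\xi+\eta)-J(\xi))\cdot\eta\approx(|\xi|+|\eta|)^{p-2}|\eta|^2,\\
B^*(\xi,I)&\approx(|\xi|^{p-1}+|I|)^{p'-2}|I|^2 .
\end{split}
\end{equation}
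Clarkson's inequality in an inner product space reads
\begin{equation}\label{Cl}
|a+b|^q+|a-b|^q\ge2|a|^q+2|b|^q\qquad(q>2).
\end{equation}
It is reversed for $q<2$, and equality holds only if $a=0$ or $b=0$.

Fix an open ball $G\supset\ol\Omega$. Unmarked integrals and norms in Sections \ref{s2} and \ref{s4} are over $G$. Let $\cS$ be the set of solutions defined near $\ol G$, and let $Z$ be the space of divergence free fields in $L^{p'}(G)$. For $g\in W^{1,p}(G)$, let $u^g\in g+W_0^{1,p}(G)$ be the solution, and put
\[
E(g)=\int W(\nabla u^g),\quad J^g=J(\nabla u^g),\quad D(k,g)=E(k+g)-E(k)-\int J^k\cdot\nabla g .
\]
Expanding around $u^{k+g}$ gives, for $v\in g+W_0^{1,p}(G)$ and $I\in Z$,
\begin{align}
\int B(\nabla u^k,\nabla v)&=D(k,g)+\int B\bigl(\nabla u^{k+g},\nabla(v-u^{k+g}+u^k)\bigr),\label{primal}\\
\int \bigl(I\cdot\nabla g-B^*(\nabla u^k,I)\bigr)&=D(k,g)-\int B^*\bigl(\nabla u^{k+g},I-J^{k+g}+J^k\bigr).\label{dual}
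\end{align}
Thus $D(k,\cdot)$ is the boundary energy of a new medium with energy density $B(\nabla u^k,\cdot)$. The next two lemmas supply useful choices of $k$. We call an open set $V\subset\R^n$ \emph{rooted} if each of its components meets $\R^n\setminus\ol G$.

\begin{lemma}\label{large}
Let $A$ have the Runge property and let $V$ be rooted. There are $k_j\in\cS$ such that $\nabla k_j\to0$ in $L^p(G\setminus V)$ and $|\nabla k_j|\to\infty$ in measure in $V\cap G$.
\end{lemma}
\begin{proof}
If $x$ is a Lebesgue point of $A$, the gradient of the solution in $B(x,2r)$ with boundary values $x_1$ tends to $e_1$ in $L^p$ mean as $r\to0$. By Vitali's theorem there are finitely many disjoint closed balls in $V\cap G$, and solutions near them, whose gradients exceed $j$ in all of $V\cap G$ except a set of measure $1/j$. Let $K$ be the union of these balls and $\ol G\setminus V$, and take the zero solution near $\ol G\setminus V$. The complement of $K$ is connected, so the Runge property applies with $K'=\ol G$.
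\end{proof}

A \emph{fibration} is a map $\pi:\R^n\to\R^{n-1}$ consisting of $n-1$ components of a diffeomorphism that is linear outside a compact set. For small $\ell>0$ and $0<s\le1$, take the open cubes of side $s\ell^{1+1/n}$ centred at the points of $\ell\mathbb Z^{n-1}$. Their preimages under $\pi$ are called tubes, and $V_\ell(s)$ is the union of the tubes.

Let $\rho_\ell:\R^{n-1}\to\R^{n-1}$ act on each coordinate by the continuous function that equals $m\ell$ on $|t-m\ell|\le\ell^{1+1/n}/2$, $m\in\mathbb Z$, and is affine in between. Then $\rho_\ell\circ\pi$ is locally constant in $V_\ell(1)$. Also $\rho_\ell$ tends uniformly to the identity, and $D\rho_\ell\to\Id$ boundedly and in measure. If $v$ vanishes on a concentric subcube or shell of fixed proportion in each cube, Poincar\'e's inequality in the period cells gives
\begin{equation}\label{poinc}
\|v\|_p\le C\ell^{1/n}\|\nabla v\|_p .
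\end{equation}
For $w\in\cS$ and $g\in W^{1,p}(G)$ we write
\[
\err(w,g)=\|g-w\|_{W^{1,p}}^p+\int B(\nabla w,\nabla(g-w)).
\]

\begin{lemma}\label{tubes}
Let $A$ have the Runge property and let $\psi_\ell\to\psi$ in $W^{1,p}(2G)$. Let $N\subset\R^{n-1}$ be an open set with $\nabla\psi=0$ outside $\pi^{-1}(N)$. There are $w_\ell\in\cS$, and functions $b_\ell$ supported in the tubes of $V_\ell(1/2)$ with centres in $N$, such that $\err(w_\ell,\psi_\ell+b_\ell)\to0$.
\end{lemma}
\begin{proof}
In this proof we keep only the tubes with centres in $N$. Let $v_\ell$ minimize the energy in $2G$ among functions equal to $\psi_\ell$ on the boundary and in $V_\ell(1/8)$. By \eqref{poinc}, any weak limit of $v_\ell$ equals $\psi$ in $\pi^{-1}(N)$. Its energy is at most that of $\psi$, so it equals $\psi$ everywhere and the convergence is strong.

The function $v_\ell$ is a solution near $K=\ol G\setminus V_\ell(1/4)$, and $K$ has connected complement. Hence we can take $w_\ell\in\cS$ as close to $v_\ell$ near $K$ as we wish. Let $\eta$ be a cutoff function equal to one in $V_\ell(1/4)$, supported in $V_\ell(1/2)$, with $|\nabla\eta|\le C\ell^{-1-1/n}$. Put $b_\ell=\eta(w_\ell-\psi_\ell)$. Then $\psi_\ell+b_\ell-w_\ell=(1-\eta)(\psi_\ell-w_\ell)$. Since $\psi_\ell-v_\ell$ vanishes in $V_\ell(1/8)$, Poincar\'e's inequality in the cubes bounds the $W^{1,p}$ norm of this function by $C\|\psi_\ell-v_\ell\|_{W^{1,p}(2G)}+o(1)$. It vanishes in $V_\ell(1/4)$, and elsewhere $\nabla w_\ell$ is bounded in $L^p$. The claim follows from \eqref{B}.
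\end{proof}

\section{Wolff solutions and Runge approximation}\label{s3}

We call $A$ \emph{piecewise smooth} if $\R^n$ is the union of the closures of finitely many disjoint open sets $D_i$ with Lipschitz boundaries, and $A=\sigma_i^{2/p}A_i$ in $D_i$. Here $A_i$ is a constant matrix and $\sigma_i$ is smooth and positive near $\ol{D_i}$. For $M>1$ let $\mathcal A_M$ be the set of conductivities with $M^{-1}\Id\le A\le M\,\Id$. With the $L^1(\Omega)$ distance it is a complete metric space.

\begin{thm}\label{runge}
Piecewise smooth conductivities have the Runge property. So do all conductivities in a residual subset of $\mathcal A_M$, and all those in a residual subset of the scalar elements of $\mathcal A_M$.
\end{thm}

The proof uses Wolff type solutions that carry prescribed data to a sphere. They carry Dirichlet data if $p>2$ and Neumann data if $p<2$. Put $\beta=p-2$, and fix a smooth $\eta$ that is zero on $(-\infty,0]$ and one on $[1,\infty)$.

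\begin{lemma}\label{wolff}
Let $A$ be smooth and scalar near a point $x_1\ne x_0$. Then $x_1$ has a neighbourhood $N$ with the following property. Let $Q=B(x_0,R)$ with $R$ close to $|x_1-x_0|$, and let $z=\log(R/|x-x_0|)$. Let $\phi$ be a function on $\partial Q$, smooth if $p>2$ and H\"older continuous if $p<2$, and extend it to be constant on rays from $x_0$. Then there are $\kappa>0$ and, for small $h>0$, solutions $U_h$ in $N\cap\{z>\kappa h\}$ with $|\nabla U_h|\approx e^{z/h}$ such that:
\begin{enumerate}
\item if $p>2$, then $|U_h-\phi|\le Che^{z/h}$;
\item if $p<2$, then $|U_h|\le Che^{z/h}$, and the measures $J(\nabla U_h)\cdot\nabla\eta_h\,dx$ converge weakly in $N$ to the surface measure $\phi\,dS$ on $\partial Q$. Here $\eta_h=\eta(z/h-\kappa-2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use coordinates $(z,\theta,y)$, where $\theta$ is the polar angle about an axis through $x_0$ that avoids $x_1$, and $y$ is a coordinate on $S^{n-2}$. The equation becomes
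\[
\mathcal N(u)=\dv(\gamma|Du|_g^{\beta}g^{-1}Du)=0,\qquad g=dz^2+d\theta^2+g'(\theta,y),
\]
with $\gamma$ smooth and positive. In Steps 1--3 the origin is at $x_1$. Shifting $z$ afterwards only multiplies the solution by a constant. We write $|\cdot|_{k,\alpha}$ for the $C^{k,\alpha}$ norm on a ball of radius $h$ rescaled to unit size, and $C_h^{k,\alpha}$ for the supremum of these norms.

\emph{Step 1: an approximate solution.} By \cite[Lemma 3.1]{BKS} with initial data $(1,0)$, there is a smooth even periodic function $a$ such that $q=(a,a')$ never vanishes and $w=e^za(\theta)$ is $p$-harmonic in the plane. The linearization at $w$ is
\[
\mathcal L=\dv(e^{\beta z}c(\theta)\nabla),\qquad c=|q|^\beta(\Id+\beta\,q\otimes q/|q|^2).
\]
For a function $b(\theta)$ and a $2\times2$ matrix $P$, put
\[
\mathcal Tb=e^{(1-p)z}\mathcal L(e^zb),\qquad \mathcal CP=e^{(1-p)z}\mathcal L\bigl(\nabla w\cdot P(z,\theta)\bigr).
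\]
The function $\mathcal CP$ is the first variation of the equation for $w\circ(\Id+\eps P)$. Hence it is a periodic function of $\theta$ alone, and it vanishes when $P$ is a conformal matrix.

All solutions of the ordinary differential equation $\mathcal Tb=0$ are periodic, since $a$ and $a'$ are independent solutions. So on periodic functions the range of $\mathcal T$ has codimension two. If $P_\lambda$ has columns $0$ and $\lambda\in\R^2$, then $\mathcal CP_\lambda=\mathcal T(\theta(\lambda_1a+\lambda_2a'))$, which lies in that range only for $\lambda=0$. Thus every smooth $F(x,s)$, periodic in $s$, equals $\mathcal Tb(x,\cdot)+\mathcal CP_{\lambda(x)}$ with smooth $b,\lambda$. Solve
\[
(\partial_z+i\partial_\theta)(\varphi_1+i\varphi_2)=-\lambda_2+i\lambda_1
\]
near the origin by the Cauchy transform. Then $D_{z,\theta}\varphi-P_\lambda$ is conformal, and so
\begin{equation}\label{cell}
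\mathcal Tb+\mathcal C(D_{z,\theta}\varphi)=F .
\end{equation}

Now take
\[
u_0=he^{z_*/h}\bigl(a(s)+hb(x,s)\bigr)\big|_{s=\theta_*/h},\qquad (z_*,\theta_*)=(z,\theta)+h\varphi(x),
\]
where $b$ and $\varphi$ are polynomials in $h$. Then $he^{(1-p)z_*/h}\mathcal N(u_0)=\mathcal R(x,\theta_*/h,h)$, where $\mathcal R$ is smooth, periodic in its second variable and zero at $h=0$. Adding $h^k(\dot b,\dot\varphi)$ to $(b,\varphi)$ changes $\mathcal R$ by
\[
h^{k+1}\gamma\bigl(\mathcal T\dot b+\mathcal C(D_{z,\theta}\dot\varphi)\bigr)+O(h^{k+2}).
\]
Derivatives in $y$ do not appear at this order because $g$ is block diagonal. Using \eqref{cell} repeatedly, we obtain $\mathcal R=O(h^{n+4})$ with all derivatives.

\emph{Step 2: the linearized operator.} Since $c_{12}/c_{22}$ is odd, there is a periodic $\zeta$ with $\zeta'=-c_{12}/c_{22}$. Choose a periodic $\omega$ such that $1+\omega'$ is a constant multiple of $e^{\beta\zeta}/c_{22}$. The coordinates
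\[
t=z_*+h\zeta(\theta_*/h),\qquad \vartheta=\theta_*+h\omega(\theta_*/h),\qquad x'=(\vartheta,y)
\]
are uniformly bi-Lipschitz and differ from the old ones by $O(h)$.

Suppose that, in the old coordinates, $Du=e^{z_*/h}((q(\theta_*/h),0)+O(h))$ with the error measured in $C_h^{1,\alpha}$. This holds for $u_0$. In the new coordinates the linearization at $u$ is $\dv(\mathcal AD)$, where
\[
\mathcal A=\gamma e^{\beta t/h}\bigl(\diag(m,\mathsf b)+O(h)\bigr),\qquad \mathsf b=\diag\bigl(m_1,\,m_2\,g'(x')^{-1}\bigr).
\]
Here $m,m_2$ are positive periodic functions of $\vartheta/h$. The choice of $\zeta$ removes the mixed entry, and the choice of $\omega$ makes $m_1$ a positive constant. Therefore
\[
L:=h^2(\gamma m)^{-1}e^{-\beta t/h}\dv(\mathcal AD)=h^2\partial_t^2+\beta h\partial_t-H+hL_1 ,
\]
where $H=-h^2m^{-1}\dv_{x'}(\mathsf bD_{x'})$, and $L_1$ is a combination of $(hD)^\nu$, $1\le|\nu|\le2$, with coefficients bounded in $C_h^{0,\alpha}$. With the same normalization, $\mathcal N(u+v)-\mathcal N(u)$ becomes $Lv+\mathcal Q(v)$. Taylor's formula gives
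\begin{equation}\label{quad}
|\mathcal Q(v)-\mathcal Q(v')|_{0,\alpha}\le Che^{-t/h}\bigl(|Dv|_{1,\alpha}+|Dv'|_{1,\alpha}\bigr)|Dv-Dv'|_{1,\alpha}
\end{equation}
wherever $|Dv|_{1,\alpha}$ and $|Dv'|_{1,\alpha}$ are at most a small multiple of $e^{t/h}$.

\emph{Step 3: an exact solution.} Extend $g'$ to $\R^{n-1}$, constant outside a compact set. Then $H$ is self-adjoint and nonnegative on $L^2(m\,dx')$. By elliptic regularity, $\|(1+H)^{k/2}v\|$ is uniformly equivalent to the semiclassical $H^k$ norm for $k=1,2$. With $S=(H+\beta^2/4)^{1/2}$ we have
\[
e^{-t/h}Le^{t/h}=(h\partial_t+\tfrac p2+S)(h\partial_t+\tfrac p2-S)+hL_2,
\]
where $L_2$ has semiclassical order two and bounded coefficients.

For real $\lambda$, solve $(h\partial_t+\lambda)r=f$ on $(-\delta,\delta)$ from the left if $\lambda\ge0$ and from the right otherwise. Then $\|r\|_{L^2}\le\min(2\delta/h,1/|\lambda|)\|f\|_{L^2}$. By the spectral theorem, the product above has a right inverse from $L^2$ to semiclassical $H^2$ of norm at most $C(1+\delta/h)$. Fix $\delta$ small. A Neumann series then absorbs $hL_2$ in the cube $(-\delta,\delta)^n$. By interior Schauder estimates \cite{GT}, the resulting right inverse maps $C_h^{0,\alpha}$ to $C_h^{2,\alpha}$ of a smaller cube with norm at most $Ch^{-1-n/2}$.

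Write $U=u_0+he^{t/h}r$ and cut off the error term and the quadratic term. The equation for $r$ has a source of size $O(h^{n+4})$. By \eqref{quad} it defines a contraction on the ball $\|r\|_{C^{2,\alpha}_h}\le h^{2+n/2}$. We obtain a solution $U$ in a fixed neighbourhood of $x_1$, and Step 2 applies to it.

\emph{Step 4: the data.} Now let $L$ be the linearization at $U$, normalize $z$ as in the statement, and work in a smaller cube, again written $(-\delta,\delta)^n$. The operator $L$ satisfies the maximum principle. Since $m_1$ is constant, $L\psi=O(h^2)$ for every smooth $\psi=\psi(x')$.

If $p>2$, let $Lv_1=0$ with $v_1=\phi(x')$ on the boundary. Since $L(\delta-t)\le-\beta h/2$, we get $|v_1-\phi(x')|\le Ch$.

If $p<2$, write $\phi\,dS=\phi_1\,dx'$ and take $\omega_1\in C_c^\infty((\delta/2,2\delta/3))$ with integral one. Let $\dv(\mathcal ADv_1)=-\omega_1(t)\phi_1(x')$ with zero boundary values. Put $t_1=3\delta/4$ and
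\[
\varrho(t)=e^{-C_1t}(t_1-t)_+^3,\qquad \bar v(t)=\int_{-\delta}^te^{-\beta s/h}\varrho(s)\,ds .
\]
For large $C_1$,
\[
L\bar v=h^2e^{-\beta t/h}\bigl(\varrho'+O(\varrho+h|\varrho'|)\bigr)\le\tfrac12h^2e^{-\beta t/h}\varrho' .
\]
Hence $|v_1|\le C\bar v\le Che^{-\beta\min(t,t_1)/h}$.

In both cases Schauder estimates give $|Dv_1|_{1,\alpha}\le Ce^{\mu t/h}$ in the interior, where $\mu=\max(0,-\beta)<1$. If $p<2$, they also show that $\mathcal ADv_1$ is exponentially small for $t>4\delta/5$. Test the equation with $\tilde\eta\psi(x')$, where $\psi$ has compact support and $\tilde\eta$ is $\eta_h$ cut off in $t>4\delta/5$. An integration by parts gives
\[
\int\tilde\eta\,\mathcal ADv_1\cdot D\psi=-\int v_1\bigl(\tilde\eta\dv(\mathcal AD\psi)+D\tilde\eta\cdot\mathcal AD\psi\bigr)=O(h).
\]
Therefore, for any fixed $\kappa$,
\begin{equation}\label{flux}
\int\psi\,\mathcal ADv_1\cdot D\eta_h\to\int\psi\phi_1\,dx' .
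\end{equation}

\emph{Step 5: the correction.} Let $0<\eps<\min(|\beta|,1-\mu)$ and $\nu=\mu-\eps$. Then $\nu(\nu+\beta)<0$, so $Le^{\nu t/h}\le-ce^{\nu t/h}$. Thus the Dirichlet inverse $L^{-1}$ maps $e^{\nu t/h}C_h^{0,\alpha}$ into interior $e^{\nu t/h}C_h^{2,\alpha}$ with uniformly bounded norm.

Let $\chi$ be a cutoff function supported in $(-\delta/2,\delta/2)^n$ and equal to one in $(-\delta/4,\delta/4)^n$. Consider
\[
v_2\mapsto-L^{-1}\bigl[\chi\,\eta(t/h-\kappa_0)\,\mathcal Q(v_1+v_2)\bigr]
\]
on the set $|v_2|_{2,\alpha}\le he^{\nu t/h}$. By \eqref{quad}, the bracket is at most $Ce^{-(1-\mu-\eps)\kappa_0}he^{\nu t/h}$, and the Lipschitz constant is at most $Ce^{-(1-\mu)\kappa_0}$. For large $\kappa_0$ there is a fixed point. Then $U_h=U+v_1+v_2$ is a solution in $N\cap\{z>\kappa h\}$ for suitable $N$ and $\kappa$, and it has the stated pointwise bounds.

If $p<2$, the current of $U_h$ is the sum of three divergence free fields. The first is $\mathcal ADv_1$. The second is the current of $U$, which is $O(e^{(p-1)t/h})$ in all of $N$. The third is $O(e^{-\eps t/h})$ for $z>\kappa h$. Testing the second with $(1-\eta_h)\psi$ and the third with $\eta_h\psi$, where $\psi\in C_c^\infty(N)$, shows that they contribute $O(h)$ to the measures in (2). These measures have bounded mass and concentrate on $\partial Q$, so \eqref{flux} proves (2).
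\end{proof}

Let $G'$ be a bounded open set and $X=W_0^{1,p}(G')$. For open $V\subset G'$, let $X_V$ consist of the functions in $X$ that vanish a.e.\ in $V$. Let $P_Vg$ be the minimizer of the energy in $g+X_V$. By uniform convexity, $P_Vg$ depends continuously on $g\in X$ and on $A\in\mathcal A_M$, and $P_{V_j}g\to P_Vg$ if $V_j$ increases to $V$. It does not depend on $A|_V$.

For $V_0\subset V$ we write $V_0\prec V$ if every $u\in P_VX$ is a limit of functions in $P_{V_0}X$, in the sense that the functions and their gradients converge in $L^p(G'\setminus V)$. This relation is transitive and is preserved under increasing unions of the sets $V$.

\begin{lemma}\label{bite}
Let $O\subset G'$ be open, and let $Q_0\Subset G'$ be a ball with $\ol{Q_0}\setminus O=\{x_1\}\subset\partial Q_0$. If $A$ is smooth and scalar near $x_1$, then $O\prec O\cup Q$ for every slightly larger concentric ball $Q$.
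\end{lemma}
\begin{proof}
If $Q$ is close to $Q_0$, the compact set $F=\ol Q\setminus O$ lies in the neighbourhood $N$ of Lemma \ref{wolff}. Take $\chi\in C_c^\infty(N)$ equal to one near $F$. Put $\chi_h=\chi\,\eta(z/h-\kappa-1)$ and $\Sigma_h=\{0<z<(\kappa+3)h\}$.

Given $u\in P_{O\cup Q}X$, we will define $u_h\in X$ with $u_h=u$ outside $Q$. Put $r=P_Ou_h-u_h\in X_O$ and
\[
d=\int_{G'}\bigl(J(\nabla u_h+\nabla r)-J(\nabla u_h)\bigr)\cdot\nabla r=-\int_{G'}J(\nabla u_h)\cdot\nabla r .
\]
By \eqref{B} and Poincar\'e's inequality outside $Q$, it suffices to show that $d\to0$. Note that in $Q$ the function $r$ is supported in $F$.

Let $p>2$. By density we may assume that $u=P_{O\cup Q}g$ with $g$ smooth. Take $\phi=g|_{\partial Q}$ and $u_h=u+\chi_h(U_h-g)$. Then $\nabla u_h$ is bounded in $\Sigma_h$, and $u_h=U_h$ near the support of $\eta_hr$. Hence
\[
\Bigl|\int_QJ(\nabla u_h)\cdot\nabla r\Bigr|\le C\int_{\Sigma_h}\bigl(|\nabla r|+|r|/h\bigr)\le C\int_Q|\nabla r| ,
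\]
where the last step uses that $r$ vanishes near the centre of $Q$. On the other hand,
\[
d\ge c\int_{G'}|\nabla r|^p+c\int_{Q\setminus\Sigma_h}e^{\beta z/h}|\nabla r|^2 .
\]
H\"older's inequality gives $\int_Q|\nabla r|\le o(1)(1+d)$. It follows that $d$ is bounded and that every weak limit of $r$ lies in $X_{O\cup Q}$. Then $\int_{G'\setminus Q}J(\nabla u)\cdot\nabla r\to0$, so $d\to0$.

Let $p<2$. By density we may assume that $u$ is a solution outside a compact subset of $O\cup Q$. Then $u$ is $C^{1,\alpha}$ near $\partial Q\setminus O$ by \cite{To}. Choose $\phi$ to agree there with the component of $J(\nabla u)$ along the inner normal of $Q$. Then
\[
\int_{G'\setminus Q}J(\nabla u)\cdot\nabla r=\int_{\partial Q}\phi r\,dS .
\]
Cut off $u$ inside $Q$ so that it is Lipschitz near $F$, and put $u_h=u+\chi_hU_h$. In $F$ we have $J(\nabla u_h)=\eta_hJ(\nabla U_h)+O(e^{\beta z/h})$. Therefore
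\[
\int_QJ(\nabla u_h)\cdot\nabla r=-\int\chi r\,J(\nabla U_h)\cdot\nabla\eta_h+O\Bigl(\int_Qe^{\beta z/h}|\nabla r|\Bigr).
\]
Up to an error of the same size, we may replace $r$ in the first term by its trace on $\partial Q$, extended along rays. That term becomes $-\int_{\partial Q}\phi_hr\,dS$, where $\phi_h$ is bounded and tends weakly to $\chi\phi$. The trace map is compact, so
\[
d\le o(1)\|r\|_{W^{1,p}(G'\setminus\ol Q)}+C\int_Qe^{\beta z/h}|\nabla r| .
\]
The norm is at most $C(1+d)$. For any $\eps>0$,
\[
e^{\beta z/h}|\nabla r|\le\eps\,(e^{z/h}+|\nabla r|)^{p-2}|\nabla r|^2+C_\eps e^{\beta z/h}.
\]
Since $\int_Qe^{\beta z/h}\to0$, we obtain $d\le o(1)(1+d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{runge}]
Let $A$ be piecewise smooth. We claim that
\begin{equation}\label{push}
V_0\prec V\quad\text{whenever every component of $V$ meets $V_0\subset V$.}
\end{equation}
By the lemmas of Zorn and Lindel\"of there is a maximal open $O\subset V$ with $V_0\prec O$. Suppose that $\Gamma=\partial O\cap V$ is nonempty.

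Assume first that near some point of $\Gamma$ the conductivity agrees a.e.\ outside $O$ with a smooth multiple of a constant matrix. The relation $O\prec O\cup Q$ does not involve $A|_O$. After changing $A$ in $O$ and making a linear change of variables, we may therefore assume that $A$ is smooth and scalar near that point. There is a small ball in $O$ whose closure meets $\Gamma$ at exactly one nearby point. Lemma \ref{bite} then contradicts maximality.

Otherwise $\Gamma\subset\bigcup\partial D_i$, and the exterior of $O$ accumulates at every point of $\Gamma$. Choose $x\in\Gamma$ lying in the fewest sets $\partial D_i$, and choose $i$ such that $D_i\setminus\ol O$ accumulates at $x$. Near $x$ we have $\Gamma\subset\partial D_i$, so each side of the Lipschitz graph $\partial D_i$ is contained in $O$ or is disjoint from it. The side in $D_i$ is disjoint from $O$, and so the other side is contained in $O$. This is the previous case. Thus \eqref{push} holds.

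Next let $K\subset K'$ and $u$ be as in the definition of the Runge property, and let $G'\supset K'$ be a ball. A cutoff of $u$ solves the equation outside a compact subset of $G'\setminus K$. We can cover that subset by a finite union $V\Subset G'\setminus K$ of rational balls, in such a way that each component of $V$ contains a rational ball whose closure avoids $K'$. Let $V_0$ be the union of the latter balls. The cutoff belongs to $P_VX$, and the functions in $P_{V_0}X$ are solutions near $K'$. So the Runge property follows from countably many instances of \eqref{push}.

Fix one such instance, a function $g$ from a countable dense subset of $X$, and an integer $m$. The set of $A\in\mathcal A_M$ for which some $P_{V_0}g'$ is within $1/m$ of $P_Vg$ outside $V$ is open. It contains all conductivities that are constant in finitely many disjoint closed cubes and equal to $\Id$ elsewhere. These are dense, also within the scalar class. The intersection of these countably many open sets is the required residual set.
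\end{proof}

\section{Main result and the proof}\label{s4}

\begin{thm}\label{main}
Let $n\ge3$, $1<p<\infty$ and $p\ne2$. Let $A$ and $\tilde A$ be conductivities with the Runge property, and suppose that $\Lambda_A=\Lambda_{\tilde A}$. Then there is a homeomorphism $\Phi$ of $\R^n$, equal to the identity outside $\Omega$, such that
\begin{equation}\label{gauge}
D\Phi\,\tilde A\,D\Phi^T=|\det D\Phi|^{2/p}\,A\circ\Phi\quad\text{a.e.}
\end{equation}
The map $\Phi$ is bi-Lipschitz if $p\ne n$ and quasiconformal if $p=n$. If $A$ and $\tilde A$ are scalar, then $A=\tilde A$.
\end{thm}

Conversely, such changes of variables preserve the DN map. Together with Theorem \ref{runge} we obtain the following.

\begin{corollary}
Let $n\ge3$ and $p\neq2$.
\begin{enumerate}
\item Two piecewise smooth scalar conductivities with the same DN map are equal. Their partitions need not be known or related.
\item There is a residual set in $\mathcal A_M$ on which the DN map determines $A$ up to \eqref{gauge}.
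\item There is a residual set of scalar conductivities in $\mathcal A_M$ on which the DN map is injective.
\end{enumerate}
\end{corollary}

For the rest of this section we assume the hypotheses of Theorem \ref{main}. A tilde marks objects belonging to $\tilde A$. Minimizing first inside $\Omega$ shows that $\tilde E=E$ and that $\tilde u^g=u^g$ outside $\Omega$. Hence
\[
\tilde D(k,g)=D(k,g).
\]
Each $u\in\cS$ has a counterpart $\tilde u\in\tilde\cS$ that equals $u$ outside $\Omega$. This correspondence is bijective and commutes with multiplying by and adding constants. Consider the closed set
\[
\mathcal G=\{(y,x)\in\ol G\times\ol G:\ \tilde u(y)=u(x)\text{ for all }u\in\cS\}.
\]
By the Runge property both $\cS$ and $\tilde\cS$ separate points, so both projections of $\mathcal G$ are injective. If both have dense range, then $\mathcal G$ is the graph of a homeomorphism $\Phi$, equal to the identity outside $\Omega$.

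\begin{prop}\label{iso}
The set $\mathcal G$ is the graph of a homeomorphism $\Phi$, and
\begin{equation}\label{energy}
\int\tilde W(\nabla(\psi\circ\Phi))=\int W(\nabla\psi),\qquad\psi\in C_c^\infty(G).
\end{equation}
\end{prop}

Lemmas \ref{T}--\ref{points} lead to this proposition for $p>2$, and Lemmas \ref{realize} and \ref{linear} for $p<2$. The theorem is deduced from it at the end of the section.

\subsection{The case $p>2$}

Let $V$ be rooted. Call $g\in W^{1,p}(G)$ \emph{admissible} if $\nabla g=0$ a.e.\ in $V\cap G$. Let $E_V(g)$ be the least $A$-energy of an admissible $v\in g+W_0^{1,p}(G)$. Since $V$ is rooted, every such $v$ equals $g$ in $V\cap G$. We write $\vee$ and $\wedge$ for maximum and minimum.

\begin{lemma}\label{T}
There is an order preserving map $T$ from admissible functions to $L^p(G)$, with $T0=0$ and $T(g+c)=Tg+c$ for constants $c$, such that
\begin{equation}\label{Ta}
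\|Tg-\tilde w\|_p^p\le C\err(w,g)\qquad(w\in\cS)
\end{equation}
and
\begin{multline}\label{Tb}
\|T(g\vee g')-Tg\vee Tg'\|_p^p+\|T(g\wedge g')-Tg\wedge Tg'\|_p^p\\
\le C\bigl(E_V(g)+E_V(g')-E_V(g\vee g')-E_V(g\wedge g')\bigr).
\end{multline}
The constant $C$ does not depend on $V$.
\end{lemma}
\begin{proof}
Take $k_j$ from Lemma \ref{large}. We first show that $D(k_j,g)\to E_V(g)$ for admissible $g$. The upper bound follows by using the minimizer for $E_V(g)$ in \eqref{primal}. For the lower bound, the minimizers in \eqref{primal} are bounded in $W^{1,p}$ by \eqref{B}, and their gradients tend to zero in measure in $V\cap G$. So their weak limits are admissible, and lower semicontinuity in $G\setminus V$ gives the claim.

In the second medium put
\[
T_jg=\tilde u^{k_j+g}-\tilde u^{k_j},\qquad \mathcal F_j(v)=\int\tilde B(\nabla\tilde u^{k_j},\nabla v).
\]
By \eqref{primal} and \eqref{B}, we have $\mathcal F_j(T_jg)=D(k_j,g)$ and
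\begin{equation}\label{coerc}
\mathcal F_j(v)\ge D(k_j,g)+c\|v-T_jg\|_p^p\qquad(v\in g+W_0^{1,p}).
\end{equation}
The sequence $T_jg$ is bounded in $W^{1,p}$. Let $Tg$ be its $L^p$ limit along a fixed free ultrafilter. The map $T$ preserves order by the comparison principle. Since $\mathcal F_j(v\vee v')+\mathcal F_j(v\wedge v')=\mathcal F_j(v)+\mathcal F_j(v')$, applying \eqref{coerc} to $T_jg\vee T_jg'$ and $T_jg\wedge T_jg'$ proves \eqref{Tb}.

Next put $v_\pm=\frac12(T_jg\pm T_j(-g))$. Then $v_+\in W_0^{1,p}$ and $v_-\in g+W_0^{1,p}$. Clarkson's inequality \eqref{Cl} gives
\begin{align*}
D(k_j,g)+D(k_j,-g)&\ge2\mathcal F_j(v_+)+2\int\tilde W(\nabla v_-)\\
&\ge c\|v_+\|_p^p+2E(g)+c\|v_--\tilde u^g\|_p^p .
\end{align*}
Hence $\|Tg-\tilde u^g\|_p^p\le C(E_V(g)-E(g))$. For $w\in\cS$, the convexity of $E$ gives
\[
E_V(g)-E(g)\le\int W(\nabla g)-E(g)\le\int B(\nabla w,\nabla(g-w)).
\]
Finally $\|\nabla(\tilde u^g-\tilde w)\|_p^p\le CD(w,g-w)\le C\err(w,g)$, and $\tilde u^g-\tilde w$ has the boundary values of $g-w$. This proves \eqref{Ta}.
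\end{proof}

We say that a compact set $K\subset\ol G$ \emph{controls} $y\in G$ if $\tilde u(y)\le\max_Ku$ for all $u\in\cS$.

\begin{lemma}\label{control}
For every fibration $\pi$ and every $y\in G$, some fibre $\pi^{-1}(t)\cap\ol G$ controls $y$.
\end{lemma}
\begin{proof}
Cover $\pi(\ol G)$ by finitely many open balls $O_i$ that meet it, and put $K_i=\pi^{-1}(\ol{O_i})\cap\ol G$. We will prove that
\begin{equation}\label{cover}
u_i\in\cS\text{ and }u_i<0\text{ on }K_i\text{ for all }i\quad\Longrightarrow\quad\min_i\tilde u_i\le0\text{ in }G .
\end{equation}
It follows that some $K_i$ controls $y$. Letting the radii tend to zero then proves the lemma by compactness.

Choose $\chi_i',\chi_i\in C_c^\infty(O_i)$ with values in $[0,1]$, such that $\max_i\chi_i'=1$ near $\pi(\ol G)$ and $\chi_i=1$ near $\supp\chi_i'$. Write $[\chi]=\chi\circ\rho_\ell\circ\pi$. Apply Lemma \ref{tubes} to $[\chi_i]$, with a neighbourhood $N\Subset O_i\setminus\supp\chi_i'$ of $\supp\nabla\chi_i$. We obtain $w_i\in\cS$ and $g_i=[\chi_i]+b_i$, depending on $\ell$, with $\err(w_i,g_i)\to0$. For small $\ell$, the function $g_i$ vanishes outside $K_i$ and equals one on the support of $[\chi_i']$.

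\emph{Step 1.} Apply Lemma \ref{T} to the union of shells $V=V_\ell(1)\setminus\ol{V_\ell(3/4)}$. The shells separate the inner tubes from the rest of $G$, so
\begin{equation}\label{split}
E_V([\chi]+b)=E_V([\chi])+E_V(b)\quad\text{if }\supp b\subset\ol{V_\ell(1/2)} .
\end{equation}
If $\chi$ is obtained from smooth functions by finitely many lattice operations, then $[\chi]\to\chi\circ\pi$ in $W^{1,p}$. By \eqref{poinc} and lower semicontinuity,
\[
E_V([\chi])\to\int W(\nabla(\chi\circ\pi)).
\]
For two functions of this kind the right side of \eqref{Tb} therefore tends to zero. Repeated use of \eqref{Tb} gives $\max_iT[\chi_i']\to1$ in $L^p$.

Now apply \eqref{Tb} to $g=(g_i\wedge1)-1+[\chi_i']$ and $g'=0$. Here $g\vee0=[\chi_i']$ and $g\wedge0=(g_i\wedge1)-1$. The contributions of the inner tubes cancel by \eqref{split}, so the right side again tends to zero. Since $Tg_i\ge T(g_i\wedge1)$, we get
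\[
\bigl\|T[\chi_i']\wedge(1-Tg_i)_+\bigr\|_p\to0 .
\]
Together with \eqref{Ta}, this shows that
\begin{equation}\label{step1}
\bigl|\{\max_i\tilde w_i<1/2\}\bigr|\to0\quad\text{as }\ell\to0 .
\end{equation}

\emph{Step 2.} Fix $i$ and $\ell$, and write $u=u_i$. Let $V=\{0<u<\delta\}$, taken in a ball slightly larger than $G$. This set is rooted. Indeed, suppose that a component $V'$ lies in $\ol G$. The boundary of the unbounded component of $\R^n\setminus\ol{V'}$ is connected, so $u$ is identically $0$ or identically $\delta$ on it. The maximum principle gives the same value in $V'$, which is impossible.

Apply Lemma \ref{T} to this $V$. The functions $|g_i|$ and $g'=(u-\delta)_+$ vanish in $V$ and are supported on opposite sides of it. Hence $E_V(|g_i|+g')=E_V(|g_i|)+E_V(g')$, and \eqref{Tb} gives $T|g_i|\wedge Tg'=0$. The admissible function $g=(u\wedge0)+g'$ satisfies $g\le g'$, so $Tg_i\wedge Tg\le0$. Moreover $\err(u,g)\to0$ as $\delta\to0$. By \eqref{Ta},
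\[
\|(\tilde w_i\wedge\tilde u_i)_+\|_p^p\le C\err(w_i,g_i).
\]
Let $\ell\to0$. In view of \eqref{step1}, this proves \eqref{cover} almost everywhere, and then everywhere by continuity.
\end{proof}

\begin{lemma}\label{points}
For every $y\in G$ there is $x$ with $(y,x)\in\mathcal G$.
\end{lemma}
\begin{proof}
Any two fibres that control $y$ intersect, even if they belong to different fibrations. Otherwise, since their union has connected complement, there would be $u\in\cS$ close to $0$ on one and close to $1$ on the other. Applying the definition of control to $u$ and to $-u$ would give a contradiction.

By Lemma \ref{control} there is a controlling straight line in every direction, where lines are understood to be intersected with $\ol G$. Three pairwise intersecting lines with independent directions have a common point $x$, and any line that meets all three passes through $x$. Thus every line through $x$ controls $y$.

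Let $\varphi$ be a compactly supported diffeomorphism, and call the images of lines $\varphi$-lines. The same argument gives a point $x_\varphi$ such that every $\varphi$-line through $x_\varphi$ controls $y$. If $x_\varphi\ne x$, one of these curves misses $x$. Since $n\ge3$, some straight line through $x$ misses that curve, which is impossible. So $x_\varphi=x$.

Let $u\in\cS$ and $a>u(x)$. By the minimum principle, the component $O$ of $\{u<a\}$ containing $x$ is not contained in $\ol G$. Hence $O\cup(\R^n\setminus\ol G)$ is connected. Choose a line outside $\ol G$, and a diffeomorphism $\varphi$ compactly supported in this connected set that takes a point of the line to $x$. The resulting $\varphi$-line controls $y$, and its part in $\ol G$ lies in $O$. Therefore $\tilde u(y)<a$. This gives $\tilde u(y)\le u(x)$, and the same holds for $-u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{iso} for $p>2$]
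By Lemma \ref{points} and symmetry, $\mathcal G$ is the graph of a homeomorphism $\Phi$. Every solution is locally a uniform limit of elements of $\cS$. Hence $u\circ\Phi$ is an $\tilde A$-solution whenever $u$ is an $A$-solution in an open set.

Fluxes are also preserved. Let $u$ be a solution near a smooth closed connected hypersurface $\Sigma\subset G$. Its flux through $\Sigma$ is $\int J(\nabla u)\cdot\nabla\phi$, where $\phi$ is a Sobolev function that changes from one to zero near $\Sigma$. The flux of $u\circ\Phi$ through $\Phi^{-1}(\Sigma)$ is defined in the same way. By the Runge property, $u$ is a limit near $\Sigma$ of solutions defined near $\ol G\setminus Q$, where $Q$ is a small ball enclosed by $\Sigma$. For these solutions both fluxes equal the flux through $\partial G$, near which $\Phi$ is the identity. So the two fluxes of $u$ agree.

Let $\psi\in C_c^\infty(G)$, and let $a<b$ be regular values with $0\notin[a,b]$. Let $v$ be the solution in $\{a<\psi<b\}$ with boundary values $\psi$, extended by the constants $a$ and $b$. Let $v_\delta$ be its truncation to $[a+\delta,b-\delta]$. The energy of $v_\delta$ is $(b-a-2\delta)/p$ times the flux of $v$ through a regular level set of $\psi$ between $a$ and $b$. The same formula holds for $v_\delta\circ\Phi$. Letting $\delta\to0$, we find that $v\circ\Phi$ is a Sobolev function with
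\[
\int\tilde W(\nabla(v\circ\Phi))=\int W(\nabla v)\le\int_{\{a<\psi<b\}}W(\nabla\psi).
\]
Sum these functions over a fine partition of the range of $\psi$, omitting the interval that contains $0$. Up to a constant, the sums converge uniformly to $\psi$. Lower semicontinuity gives ``$\le$'' in \eqref{energy}. By approximation this inequality extends to continuous compactly supported Sobolev functions. The same inequality for $\Phi^{-1}$ then gives equality.
\end{proof}

\subsection{The case $p<2$}

Now $B(\xi,\eta)\le C|\eta|^p$, and $B(\xi,\eta)\to0$ as $\xi\to\infty$. The first lemma shows that any vector field, not necessarily a gradient, can serve as the background in \eqref{dual}.

\begin{lemma}\label{realize}
Let $\xi\in L^p(G;\R^n)$. There are $k_j\in\cS$ with $\nabla k_j\to\xi$ in measure, such that every $I\in Z$ is the $L^{p'}$ limit of fields $I_j\in Z$ with
\[
\int B^*(\nabla k_j,I_j)\to\int B^*(\xi,I).
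\]
\end{lemma}
\begin{proof}
Smooth divergence free fields on $\R^n$ are dense in $Z$. By a diagonal argument it suffices to treat finitely many such fields to a given accuracy. For these, $B^*(\eta,I)\le C(1+|\eta|^{2-p})$.

There are smooth functions $\psi$ whose gradients are bounded in $L^1$ and tend to $\xi$ in measure, as in \cite{Al}. To construct them, approximate $\xi$ by constants $\xi_Q$ on small cubes $Q$, and cut off $\xi_Q\cdot(x-x_Q)$ in a thin layer along $\partial Q$. Since $2-p<1$, the integrals $\int B^*(\nabla\psi,I)$ converge to $\int B^*(\xi,I)$. We may therefore assume that $\xi=\nabla\psi$ with $\psi$ smooth.

Apply Lemma \ref{tubes} with $\pi(x',x_n)=x'$, $N=\R^{n-1}$ and $\psi_\ell=\psi$. Then $\nabla w_\ell-\nabla\psi\to0$ in $L^p(G\setminus V_\ell(1))$, and $|G\cap V_\ell(1)|\to0$. Regard $I$ as a closed $(n-1)$-form, and let $I_\ell$ be its pullback under $(x',x_n)\mapsto(\rho_\ell(x'),x_n)$. Then $I_\ell\in Z$, and $I_\ell\to I$ boundedly and in measure. In $V_\ell(1)$ the map has rank $1<n-1$, so $I_\ell=0$ there. Hence $\int B^*(\nabla w_\ell,I_\ell)\to\int B^*(\nabla\psi,I)$.
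\end{proof}

\begin{lemma}\label{linear}
There is a linear bijection $R:Z\to Z$ with $RJ^g=\tilde J^g$ for all $g$, such that
\[
\int\tilde W^*(RI)=\int W^*(I)\qquad\text{and}\qquad RI=I\text{ outside }\Omega .
\]
\end{lemma}
\begin{proof}
Let $I\in Z$, define $\xi$ by $J(\xi)=I$, and take $k_j$ from Lemma \ref{realize}. For $I'=J^g-I$ a direct computation gives
\begin{align*}
\Gamma(g)&:=\int\bigl(I'\cdot\nabla g-B^*(\xi,I')\bigr)=\int\bigl(B(\xi,\nabla u^g)-B(\nabla u^g,\xi)\bigr)\\
&\phantom{:}=E(g)-\int I\cdot\nabla u^g+\int\xi\cdot J^g-\int W(\xi).
\end{align*}
Use the approximations of $I'$ in \eqref{dual}. This gives
\begin{equation}\label{low}
D(k_j,g)\ge\Gamma(g)+c\|J^g-I-J^{k_j+g}+J^{k_j}\|_{p'}^{p'}-o(1).
\end{equation}
By \eqref{primal} and dominated convergence, $\limsup D(k_j,g)\le\int B(\xi,\nabla u^g)$. So the $p'$th power of the distance from $I$ to the span of the currents $J^g$ is at most $C\int B(\nabla u^g,\xi)$. By Lemma \ref{large} with $V=\R^n$, this can be made arbitrarily small. Thus the currents $J^g$ span a dense subspace of $Z$, and so do the currents $\tilde J^g$.

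We now turn to the second medium. A subsequence of $\nabla\tilde u^{k_j}$ generates a Young measure $\nu$ on $\R^n\cup\{\infty\}$, see \cite{Ba}. We write $\langle\cdot\rangle$ for the average over $\zeta$ with respect to $\nu_y$. Put $\eta=\nabla\tilde u^g$. From \eqref{low} and from \eqref{primal} for $\tilde A$,
\begin{equation}\label{young}
\int\langle\tilde B(\zeta,t\eta)\rangle\ge\Gamma(tg)\qquad\text{for all }t\in\R ,
\end{equation}
where $\tilde B(\infty,\cdot)=0$. Averaging over $\pm t$ gives
\[
\int\bigl\langle\tilde W(t\eta)-\tfrac12\tilde B(\zeta,t\eta)-\tfrac12\tilde B(\zeta,-t\eta)\bigr\rangle\le\int W(\xi).
\]
The integrand is nonnegative by Clarkson's inequality. Where $\eta\ne0$, it tends to $\tilde W(\zeta)\in[0,\infty]$ as $t\to\infty$. By Lemma \ref{large} for $\tilde A$, we can choose $g$ so that $\eta\neq0$ outside a set of arbitrarily small measure. Fatou's lemma yields
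\begin{equation}\label{moment}
\int\langle\tilde W(\zeta)\rangle\le\int W(\xi).
\end{equation}
In particular $\nu$ has no mass at infinity, and $\tilde\xi=\langle\zeta\rangle$ satisfies $\int\tilde W(\tilde\xi)\le\int W(\xi)$.

Let $g$ be arbitrary again. Uniformly in $t$,
\[
\tilde B(\zeta,t\eta)=\tilde W(t\eta)-t\tilde J(\zeta)\cdot\eta+\tilde J(t\eta)\cdot\zeta+O(|\zeta|^p).
\]
By \eqref{moment}, inequality \eqref{young} becomes
\[
t\int\bigl(I\cdot\nabla u^g-\langle\tilde J(\zeta)\rangle\cdot\eta\bigr)+|t|^{p-2}t\int\bigl(\tilde\xi\cdot\tilde J^g-\xi\cdot J^g\bigr)\ge-C .
\]
Let $t\to\pm\infty$. Since $0<p-1<1$, both coefficients vanish. Thus $\int\tilde\xi\cdot\tilde J^g=\int\xi\cdot J^g$ for every $g$.

Take $I=\sum a_iJ^{g_i}$ and $\tilde I=\sum a_i\tilde J^{g_i}$. Then
\[
\int W^*(I)=\int\bigl(\xi\cdot I-W(\xi)\bigr)\le\int\bigl(\tilde\xi\cdot\tilde I-\tilde W(\tilde\xi)\bigr)\le\int\tilde W^*(\tilde I).
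\]
By symmetry equality holds. So $I\mapsto\tilde I$ is well defined and extends to the required map.
\end{proof}

\begin{proof}[Proof of Proposition \ref{iso} for $p<2$]
\emph{Step 1: a measurable point map.} By the equality case in \eqref{Cl} with $q=p'$, if $|I||I'|=0$ a.e., then $|RI||RI'|=0$ a.e.

In a ball of radius $r$, a divergence free field $I$ is the divergence of an antisymmetric matrix whose $L^{p'}$ norm is at most $Cr\|I\|_{p'}$, see \cite{IL}. Multiplying this matrix by cutoff functions gives two facts. First, every $I\in Z$ is a finite sum of elements of $Z$ supported in arbitrarily small balls. Second, if $Q$ is a ball with $2Q\subset G$, then $I$ agrees in $Q$ with an element of $Z$ of norm at most $C\|I\|_{L^{p'}(2Q)}$.

For a closed rational ball $Q$, let $Y(Q)$ be the essential union of the sets $\{RI\ne0\}$ over all $I\in Z$ supported in $Q$. Disjoint balls give essentially disjoint sets. Since $R$ is onto, the sets $Y(Q)$ with radius below any given bound cover $G$ up to a null set. So for a.e.\ $y$, the balls with $y\in Y(Q)$ intersect pairwise and include arbitrarily small ones. They have exactly one common point $\Phi(y)$.

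If $I=0$ in an open set $O$, then $RI=0$ a.e.\ in $\Phi^{-1}(O)$. If $I$ is supported outside $\ol\Omega$, then $RI=I$, because $R$ preserves the energy. Hence $\Phi(y)=y$ outside $\ol\Omega$, and $\Phi$ maps $\Omega$ into $\ol\Omega$, up to null sets.

\emph{Step 2: $R$ acts pointwise.} By the second fact, $\int_{\Phi^{-1}(Q)}|RI|^{p'}\le C\int_{2Q}|I|^{p'}$. Differentiation of measures gives
\[
\Phi_*(|RI|^{p'}dy)\le C|I|^{p'}dx .
\]
Let $P$ be the matrix function with columns $Re_1,\dots,Re_n$. For smooth $I$, apply this bound to $I-I(x_Q)$ on small cubes $Q$ and sum. We obtain $RI=P\,(I\circ\Phi)$. This formula extends $R$ to a bounded operator on all of $L^{p'}(G;\R^n)$. Since $R$ is onto, $P\ne0$ a.e., and so preimages of null sets under $\Phi$ are null.

Given $a\in\R^n$ and $\chi\in C_c^\infty(G)$, choose $\lambda\ne0$ orthogonal to $a$. The field $\chi\cos(\lambda\cdot x/\eps)a$ is within $O(\eps)$ of $Z$. Letting $\eps\to0$ in Lemma \ref{linear} gives $\Phi_*(\tilde W^*(Pa)\,dy)=W^*(a)\,dx$. So the extension also preserves the energy.

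The inverse $R^{-1}$ has an extension of the same form, with a point map $\Psi$. Testing the two compositions on the fields $e_j$ and $x_ie_j$, $i\ne j$, shows that the extensions are inverse to each other, and that $\Psi=\Phi^{-1}$ a.e.

Let $\mathcal U$ be the inverse of the adjoint of $R$. It is a bijection of $L^p(G;\R^n)$ satisfying
\[
\int\tilde W(\mathcal U\xi)=\int W(\xi),\qquad \mathcal U(m\xi)=(m\circ\Phi)\,\mathcal U\xi\quad(m\in L^\infty).
\]
For $I\in Z$ the field $RI-I$ has compact support. Hence $\mathcal U\nabla\psi-\nabla\psi$ annihilates $Z$ for every $\psi\in W^{1,p}(G)$. Therefore $\mathcal U\nabla\psi=\nabla T\psi$ with $T\psi\in\psi+W_0^{1,p}$. The map $T$ is a bounded linear bijection of $W^{1,p}(G)$, and $T\psi=\psi$ near $\partial G$. It preserves energies and boundary values, so $Tu=\tilde u$ for $u\in\cS$.

\emph{Step 3: $T$ is composition with $\Phi$.} Suppose that $\psi$ equals a constant $c$ in a slab $O=\{a<x_1<b\}\cap G$. We claim that $T\psi=c$ in $\Phi^{-1}(O)$. Put $w=\arctan(T\psi-c)$ and $m=w\circ\Psi$. For smooth $\chi$, the product rule gives
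\[
\nabla T^{-1}(w\chi)=m\,\nabla T^{-1}\chi\quad\text{in }O .
\]
The functions $T^{-1}\chi$ are dense in $W^{1,p}$. Hence each field $me_j$ is curl free in $O$, and $m$ is constant there. It vanishes near $\partial G$, which proves the claim.

Apply this to $\psi=\chi_\eps(x_1)$, where $\chi_\eps(t)=t+O(\eps)$ has slopes $0$ and $2$ on alternate intervals of length $\eps$. Then $\psi\rightharpoonup x_1$ in $W^{1,p}$, so $T\psi\to Tx_1$ in $L^p$. On the preimages of the flat slabs, $T\psi=\Phi_1+O(\eps)$. Using both choices of the flat intervals, we get $Tx_1=\Phi_1$. The other coordinates are treated in the same way.

Thus $\Phi\in W^{1,p}$ and $\mathcal Ue_j=\nabla\Phi_j$. The chain rule gives $T\psi=\psi\circ\Phi$ for smooth $\psi$, and then for all $\psi$ by density. This proves \eqref{energy}. Also $\tilde u=u\circ\Phi$ a.e.\ for $u\in\cS$. Using a countable subset of $\cS$ that is dense in the uniform norm, we see that both projections of $\mathcal G$ have full measure. So $\Phi$ agrees a.e.\ with the homeomorphism whose graph is $\mathcal G$.
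\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Extend $\Phi$ by the identity. By Proposition \ref{iso} and symmetry, $\Phi$ and $\Phi^{-1}$ belong to $W^{1,p}_{\rm loc}$. Take $\psi=\eps\chi(x)\sin(\xi\cdot x/\eps+s)$ in \eqref{energy}, average over $s$, and let $\eps\to0$. This gives
\[
\Phi_*\bigl(\tilde W(y,D\Phi^T\xi)\,dy\bigr)=W(x,\xi)\,dx\qquad(\xi\in\R^n).
\]
The area formula holds for $\Phi$ on a set of full measure \cite{Ha}, and $\Phi$ is injective. Hence
\[
\tilde W(y,D\Phi(y)^T\xi)=|\det D\Phi(y)|\,W(\Phi(y),\xi)\quad\text{for a.e. }y,
\]
which is \eqref{gauge}.

All singular values of $D\Phi$ are therefore comparable to $|\det D\Phi|^{1/p}$. If $p=n$, this says that $\Phi$ is quasiconformal. If $p\ne n$, it forces $D\Phi$ to be bounded. The same holds for $\Phi^{-1}$, so $\Phi$ is bi-Lipschitz.

If $A$ and $\tilde A$ are scalar, \eqref{gauge} shows that $\Phi$ is $1$-quasiconformal. By Liouville's theorem \cite{Geh} it is a M\"obius transformation. It is the identity outside $\Omega$, hence everywhere, and so $A=\tilde A$.
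\end{proof}

\section{Remarks}\label{s5}

\begin{rem}
The condition $p\ne2$ is essential to the method. For $p=2$ the density $B(\xi,\eta)$ does not depend on $\xi$, so a large solution does not change the medium, and Clarkson's inequality becomes an identity. The condition $n\ge3$ lets curves avoid each other in Lemma \ref{points} and lets currents pass around thin tubes in Lemma \ref{realize}.
\end{rem}

\begin{rem}
The residual sets in Theorem \ref{runge} are far from the piecewise smooth class. The conductivities with small essential oscillation on a given ball in $\Omega$ form a closed nowhere dense subset of $\mathcal A_M$. So a generic element is discontinuous at every point of $\Omega$, even after modification on a null set. The proof also gives a residual set of positive continuous scalar conductivities in the uniform topology, because the smooth ones are dense there.
\end{rem}

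\begin{rem}
Theorem \ref{main} assumes the Runge property for both conductivities. We do not know whether it holds for every bounded measurable conductivity, or even for every smooth anisotropic one. By the theorem, any counterexample to uniqueness for $p\ne2$ and $n\ge3$ must involve a conductivity for which Runge approximation fails.
\end{rem}

\end{document}
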